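\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Heat Kernels without Doubling]{Two-Sided Heat Kernel Estimates without Volume Doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove matching upper and lower heat kernel bounds for strongly local Dirichlet forms satisfying resistance estimates. The speed measure is any Radon measure of full support, and an arbitrary killing measure and an arbitrary Dirichlet domain are allowed. The constants do not depend on these data. The exponent is the least cost of a chain of balls, with one term for travelling and one for waiting. Beyond the resistance regime, the same bounds hold under a Frostman condition. Applications include all self-similar measures on rotated triangles, time changes on Sierpi\'nski carpets of any dimension, general one-dimensional diffusions, Schr\"odinger operators with reverse H\"older potentials, and all simply connected planar domains.
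\end{abstract}

\subjclass[2020]{Primary: 35K08; Secondary: 28A80, 31E05, 35J10, 60J60.}
\keywords{Heat kernel, non-doubling measure, Dirichlet form, time change, Hardy inequality}
\maketitle
\tableofcontents

\section{Background and Motivation}

A heat kernel estimate starts from the time that a diffusion needs to cross a ball. On the Sierpi\'nski gasket and carpet this time is $r^\beta$, and the resulting sub-Gaussian bounds go back to \cite{BP,BB}. In an inhomogeneous medium the crossing time is
\[
W(x,r)=F(x,r)V(x,r),
\]
where $V(x,r)=\mu(B(x,r))$ is the mass of the ball and $F(x,r)$ is the resistance across it. The passage from resistance and volume to heat kernels is developed in \cite{BCK,K1,K2}, among other works. Chang and Liu \cite{CL} recently treated space-dependent scaling functions $W$ and applied their results to rotated triangles. Matching off-diagonal bounds are in general expressed through lengths of chains \cite{HK,GT,Mu}; see also the preprint \cite{Pre} on position-dependent scaling.

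This theory rests on volume doubling, and estimates of the familiar shape even imply doubling \cite{K1,K2}. Among inhomogeneous media, however, doubling is exceptional. A self-similar measure on a rotated triangle is doubling only if three of its four weights coincide \cite{CL}. Without doubling, the known results include short-time exponents on the diagonal and their multifractal spectra \cite{BK,HKK}, bounds with fluctuation terms for nearly uniform volume growth \cite{Cr}, and Kigami's upper and near-diagonal lower bounds for time changes on carpets \cite{K3}. To our knowledge, matching bounds were not available even for a general diffusion on the line.

We obtain such bounds here.

First, under the resistance conditions of \cite{CL}, we prove for \emph{every} Radon measure $\mu$ of full support that
\begin{equation}\label{intro}
p_t(x,y)\approx\frac{\sqrt{F_t(x)F_t(y)}}{t}\exp\big(-c\,\Phi_t(x,y)\big),
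\qquad
\Phi_t(x,y)=\inf\Big\{n+\frac{t}{\max_iW(B_i)}\Big\}.
\end{equation}
Here $F_t(x)$ is the resistance at the radius where $W(x,\cdot)$ reaches $t$. The infimum is over chains of balls $B_1,\dots,B_n$ from $x$ to $y$ with $\sum_iW(AB_i)\le t$, where $A$ is a fixed constant. The term $n$ is the cost of travelling. The other term is the cost of waiting: a path of duration $t$ has to spend its spare time somewhere. For a doubling measure, a ball with $W(B)\asymp t$ is available at every point, which explains why this term is absent from the classical estimates.

Second, we show that \eqref{intro} persists with a killing measure and with Dirichlet conditions. It also persists when points are polar, provided that the data satisfy a Frostman condition.

The main consequences are the following.
\begin{itemize}
\item \textbf{Fractals with non-doubling measures.} We obtain matching bounds for all self-similar measures on rotated triangles and planar generalized carpets. In higher dimensions we cover those for which the crossing time of a cell decreases under each subdivision.
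\item \textbf{One-dimensional diffusions.} The estimate holds for every speed measure and killing measure, with absolute constants.
\item \textbf{Schr\"odinger and Dirichlet heat kernels.} We obtain a parabolic counterpart of Shen's Green function estimate \cite{Sh}, valid for all times. The same formula describes the Dirichlet heat kernel of every simply connected planar domain.
\end{itemize}

Several tools are adapted from earlier work. Our local scale is the critical radius of Fefferman--Phong and Shen \cite{Fe,Sh}. We need their inequality without doubling, where it contains Hardy inequalities of Ancona's type \cite{An}, and we prove it by Wannebo's weighting argument \cite{Wa}. We then use Davies' method \cite{Da}, which was brought to anomalous diffusions in \cite{MS}, and Murugan's way of bounding the length of chains \cite{Mu}.

\emph{Structure of the paper.} Section \ref{s2} gives the conditions and the main theorems. Section \ref{s3} constructs the weight functions on which the proof rests. Section \ref{s4} contains the applications, and Appendix \ref{app} completes the proof of the main estimate.

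\smallskip\noindent\textsc{Notation.} Positive constants $c,C$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. We write $f\approx ge^{-c\Phi}$ if $cge^{-C\Phi}\le f\le Cge^{-c\Phi}$. A ball $B=B(x,r)$ is open and comes with its center and radius. We put $\lambda B=B(x,\lambda r)$ and $F(B)=F(x,r)$, and similarly for other functions of $(x,r)$.

\section{Terminologies and Two-Sided Estimates}\label{s2}

\subsection{Conditions on the Dirichlet form}

Let $(M,d)$ be a connected metric space with precompact balls and diameter $\bar R\in(0,\infty]$. Let $m$ be a doubling Radon measure of full support, and let $(\E,\F)$ be a strongly local regular Dirichlet form on $L^2(m)$, with energy measures $\Gamma$. The measure $m$ is auxiliary. Functions in $\F$ are taken quasi-continuous, and $u_B=\fint_Bu\,dm$.

A \emph{scaling function} is a function $W_0(x,r)>0$, continuous and increasing in $r$, such that for some $0<\beta_*\le\beta^*$
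\[
c(R/r)^{\beta_*}\le \frac{W_0(x,R)}{W_0(y,r)}\le C(R/r)^{\beta^*}\qquad(r\le R,\ d(x,y)\le R).
\]
We may take $\beta^*>1$.

\begin{definition}[Reference estimate]
Condition $(\mathrm{HK})$ holds if $(\E,\F)$ has a heat kernel $p^0_t$ with respect to $m$ and there is a scaling function $W_0$ such that, for $0<t<W_0(x,\bar R)\wedge W_0(y,\bar R)$,
\[
c\,1_{\{d(x,y)\le cW_0^{-1}(x,t)\}}\le m\big(B(x,W_0^{-1}(x,t))\big)\,p^0_t(x,y)\le C\exp\Big(-c\Big(\frac{W_0(x,d(x,y))}t\Big)^{\frac1{\beta^*-1}}\Big).
\]
\end{definition}

This is the pair $(\mathrm{UE}_{\exp})+(\mathrm{NLE})$ of \cite{CL}. Assume it, and put
\[
F(x,r)=\frac{W_0(x,r)}{m(B(x,r))}.
\]
This function need not increase in $r$; on $\R^N$ it is a multiple of $r^{2-N}$. For some $\xi>0$ it satisfies
\begin{equation}\label{mod}
c(r/R)^\xi\le \frac{F(x,R)}{F(y,r)}\le C(R/r)^\xi\qquad(r\le R,\ d(x,y)\le R),
\end{equation}
which we often use without comment. Condition $(\mathrm{HK})$ enters only through the following known consequences.

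\begin{lemma}\label{known}
There are $A_1\ge7$ and $\theta_1>0$ such that the following hold for each ball $B=B(x,r)$.
\begin{itemize}
\item[$(\mathrm{PI})$] $\fint_B|u-u_B|^2dm\le CF(B)\,\Gamma(u)(A_1B)$ for $u\in\F$.
\item[$(\mathrm{CS})$] There is $\chi_B\in\F\cap C_c(2B)$ with $1_B\le\chi_B\le1$, $\E(\chi_B)\le C/F(B)$ and
\[
\int u^2d\Gamma(\chi_B)\le C\,\Gamma(u)(2B)+\frac C{F(B)}\fint_{2B}u^2dm\qquad(u\in\F).
\]
\end{itemize}
If $r\le\bar R/A_1$, then also:
\begin{itemize}
\item[$(\mathrm{MV})$] A function $v$ harmonic in $B$ satisfies $\sup_{\frac12B}v^2\le C\fint_Bv^2dm$ and $\osc_{B(x,\rho)}v\le C(\rho/r)^{\theta_1}\sup_B|v|$ for $\rho\le r$.
\item[$(\mathrm{G})$] With $\rho_j=2^{1-j}r$, the Green function of $B$ satisfies
\[
g_B(y,w)\le C\sum_{j\ge0}F(y,\rho_j)1_{\{d(y,w)<\rho_j\}}.
\]
\item[$(\mathrm{Hit})$] From q.e.\ point of $6B$, the diffusion hits $B$ before leaving $A_1B$ with probability at least $c$.
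\end{itemize}
\end{lemma}

For $W_0=r^\beta$, the first three statements are in \cite{GHL}; see \cite[Theorem 4.5]{KM} for the equivalences in a form that includes bounded spaces. Two-sided Green function bounds are in \cite{GH}, and they give $(\mathrm{Hit})$ by the maximum principle. A general $W_0$ is reduced to this case by a quasisymmetric change of metric \cite[Section 5]{BM}.

\subsection{Conditions on measures and domains}

Let $\Omega\subset M$ be open and non-empty. Let $\mu$ and $\kappa$ be Radon measures on $\Omega$, with $\mu$ of full support. They are the \emph{speed measure} and the \emph{killing measure}. We put $V(x,r)=\mu(B(x,r))$ and $W=FV$.

Fix $\theta\in(0,\beta_*]$ and $C_F\ge1$. For a ball $B$ of radius $r$, a probability measure $\nu$ on $2B$ is called \emph{$B$-Frostman} if
\begin{equation}\label{frost}
F(y,\rho)\,\nu(B(y,\rho))\le C_F(\rho/r)^\theta F(B)\qquad(y\in M,\ 0<\rho\le r).
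\end{equation}

\begin{definition}[Frostman condition]
Condition $(\mathrm{Fr})$ holds if:
\begin{enumerate}
\item[i)] for $\sigma\in\{\mu,\kappa\}$ and each ball $B$ with $4B\subset\Omega$ and $\sigma(B)>0$, there is a Borel set $E$ with $B\subset E\subset2B$ such that $\sigma|_E/\sigma(E)$ is $B$-Frostman;
\item[ii)] for each ball $B$ centered in $M\setminus\Omega$, there is a $B$-Frostman measure carried by $M\setminus\Omega$.
\end{enumerate}
\end{definition}

This puts no upper bound on $\mu(2B)/\mu(B)$. We show in Subsection \ref{prelim} that under $(\mathrm{Fr})$ the form
\[
\Q(u)=\E(u)+\int u^2d\kappa,\qquad u\in\F\cap C_c(\Omega),
\]
is closable in $L^2(\Omega,\mu)$. Let $(\Q,\D)$ be its closure, $\mathcal L\ge0$ its operator, and $P_t=e^{-t\mathcal L}$. Norms and inner products without subscript are those of $L^2(\mu)$.

\subsection{Estimates on general spaces}

Write $d_\Omega(x)=d(x,M\setminus\Omega)$, which is $\infty$ if $\Omega=M$. For $t>0$ and $x\in\Omega$ define
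\begin{gather*}
\sigma_t=t^{-1}\mu+\kappa,\qquad\Theta_t(x,r)=F(x,r)\,\sigma_t(B(x,r)),\\
r_t(x)=\sup\{r\le d_\Omega(x)/10:\ \Theta_t(x,r)\le1\},\qquad F_t(x)=F(x,r_t(x)).
\end{gather*}
We call $t$ \emph{admissible} if $r_t(x)\le\bar R$ for some $x$. Every $t$ is admissible unless $\Omega=M$ is bounded. In that case admissibility plays the role of the usual restriction $t<W(x,\bar R)$.

Fix any constant $A\ge18A_1$.

\begin{definition}[Cost of a chain]
A \emph{$t$-chain} from $x$ to $y$ is a sequence of balls $B_1,\dots,B_n$ with $x\in B_1$, $y\in B_n$ and $B_i\cap B_{i+1}\ne\emptyset$, such that
\[
AB_i\subset\Omega,\qquad F(AB_i)\,\kappa(AB_i)\le1\quad(1\le i\le n),\qquad\sum_{i=1}^nW(AB_i)\le t.
\]
Its \emph{cost} is $n+t/\max_iW(B_i)$. Let $\Phi_t(x,y)\in[1,\infty]$ be the infimum of the costs of such chains.
\end{definition}

\begin{theorem}\label{main}
Assume $(\mathrm{HK})$ and $(\mathrm{Fr})$. Then $P_t$ has a jointly continuous kernel $p_t(x,y)$ with respect to $\mu$. For all admissible $t$ and all $x,y\in\Omega$,
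\begin{equation}\label{HKE}
c\,\frac{\sqrt{F_t(x)F_t(y)}}t\,e^{-C\Phi_t(x,y)}\le p_t(x,y)\le C\,\frac{\sqrt{F_t(x)F_t(y)}}t\,e^{-c\Phi_t(x,y)}.
\end{equation}
The constants depend on $(\Omega,\mu,\kappa)$ only through $\theta$ and $C_F$.
\end{theorem}

\begin{proof}[Outline of the proof]
The complete argument is in Section \ref{s3} and Appendix \ref{app}.
\begin{itemize}
\item A Hardy inequality at the scale $r_s$ provides weight functions of controlled energy (Proposition \ref{weights}).
\item The weights give the kernel and weighted $L^2$ bounds for it (Lemma \ref{kernel}).
\item If $\Phi_t(x,y)$ is large, then either $y$ is far from $x$ or there is no place to wait near $x$. Each alternative gives the upper bound (Subsection \ref{upper}).
\item For the lower bound, the diffusion travels from $x$ and from $y$ to the ball of a chain with the largest $W$, and waits there (Subsection \ref{lower}).\qedhere
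\end{itemize}
\end{proof}

\begin{remark}
(a) Suppose that $\Omega=M$, $\kappa=0$ and $W$ is comparable to a scaling function. Then $F_t(x)/t\asymp1/V(x,r_t(x))$. Let $N_t$ be the least length of a $t$-chain. Adding the ball $B(x,cr_t(x))$ to a $t/2$-chain gives $N_t\le\Phi_t\le N_{t/2}+C$. Thus \eqref{HKE} reduces to a chain estimate of the classical type.

(b) As in sub-Gaussian estimates, the exponent is determined up to a constant factor. Where $\Phi_t$ is logarithmic, this determines a power only up to a constant factor. No estimate stable under bi-Lipschitz maps can do better, since the Dirichlet kernel of a planar sector of angle $\vartheta$ decays like $t^{-1-\pi/\vartheta}$.

(c) Some condition like $(\mathrm{Fr})$ is needed when points are polar. For $\Omega=\R^3\setminus\mathbb Z^3$ the kernel is Gaussian, while $\Phi_t\ge ct$.
\end{remark}

\subsection{Estimates under resistance conditions}

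Let $\mathcal R(x,y)$ be the effective resistance of $(\E,\F)$.

\begin{theorem}\label{res}
Suppose that $(\E,\F)$ is recurrent and that $\mathcal R(x,y)\asymp F(x,d(x,y))$ for a scaling function $F$. Then \eqref{HKE} holds for every open $\Omega\subset M$, every Radon measure $\mu$ of full support on $\Omega$, and every Radon measure $\kappa$ on $\Omega$. The constants are independent of $(\Omega,\mu,\kappa)$.
\end{theorem}

\begin{proof}
For a strongly local form and a doubling measure on a connected space, these hypotheses give $(\mathrm{HK})$ with $W_0(B)\asymp F(B)m(B)$; see \cite[Section 2.4]{CL}. If $\nu$ is any probability measure on $2B$ and $\nu(B(y,\rho))>0$, then $y\in3B$. The lower scaling bound for $F$ then gives \eqref{frost}, with constants depending only on $F$. Hence $(\mathrm{Fr})$ holds, with $E=B$ in i) and a Dirac mass in ii).
\end{proof}

Take $M=\R$ and $\E(u)=\int|u'|^2dx$, so that $F(x,r)\asymp r$. Theorem \ref{res} then estimates, with absolute constants, the transition density of a diffusion in natural scale with any speed measure and killing measure. Reflecting endpoints are included by taking for $M$ a closed half-line or a compact interval.

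\section{Constructing Weight Functions via the Local Scale}\label{s3}

We assume $(\mathrm{HK})$ and $(\mathrm{Fr})$, and write
\[
\Q_s(u)=\Q(u)+s^{-1}\|u\|^2=\E(u)+\int u^2d\sigma_s.
\]
The aim of this section is the following construction.

\begin{proposition}[Whitney balls and weights]\label{weights}
Let $\delta>0$ be a sufficiently small constant and let $s$ be admissible. There are a $1$-Lipschitz function $h$ on $\Omega$ with $cr_s\le h\le r_s\wedge2\bar R$, and balls $B_z=B(z,\delta h(z))$, $z\in Z$, with the following properties.
\begin{enumerate}
\item The balls $\frac12B_z$ cover $\Omega$. The balls $AB_z$ lie in $\Omega$, have bounded overlap, and satisfy $\Theta_s(AB_z)\le1$. If $B_z$ meets $B_{z'}$, their radii differ by a factor of at most $2$.
\item For all $u\in\D$,
\begin{equation}\label{hardy}
H(u):=\sum_{z\in Z}\frac1{F(B_z)}\fint_{B_z}u^2dm\le C\Q_s(u).
\end{equation}
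\item Let $(a_z)$ be real numbers with $|a_z-a_{z'}|\le1$ whenever $B_z$ meets $B_{z'}$. There is a continuous $\phi\in\F_{\rm loc}(\Omega)$ such that each $\phi(x)$ is a convex combination of the $a_z$ with $x\in B_z$, and
\begin{equation}\label{wt}
\int u^2d\Gamma(\phi)\le C_0\Q_s(u)\qquad(u\in\D).
\end{equation}
\end{enumerate}
\end{proposition}

We call the $B_z$ \emph{Whitney balls} and the functions $\phi$ \emph{weights}. Note that $|\phi-a_z|\le1$ and $F_s\asymp F(B_z)$ on $B_z$.

\subsection{Preliminaries: traces and the local scale}\label{prelim}

\begin{lemma}\label{trace}
A $B$-Frostman measure $\nu$ charges no set of zero capacity. For $u\in\F$,
\begin{align}
\int u^2d\nu&\le CF(B)\,\Gamma(u)(5A_1B)+C\fint_Bu^2dm,\label{tr1}\\
\fint_Bu^2dm&\le CF(B)\,\Gamma(u)(5A_1B)+C\int u^2d\nu.\label{tr2}
\end{align}
\end{lemma}

\begin{proof}
Let $u$ be continuous, let $r$ be the radius of $B$, and put $\rho_j=3\cdot2^{-j}r$. For $y\in2B$, telescoping and $(\mathrm{PI})$ give
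\[
|u(y)-u_B|\le C\sum_{j\ge0}\big[F(y,\rho_j)\,\Gamma(u)(B(y,A_1\rho_j))\big]^{1/2}.
\]
By Fubini's theorem and \eqref{frost}, the $\nu$-integral of the $j$th bracket is at most
\[
C\int_{5A_1B}F(w,A_1\rho_j)\,\nu(B(w,A_1\rho_j))\,d\Gamma(u)(w)\le C2^{-j\theta}F(B)\,\Gamma(u)(5A_1B).
\]
For the boundedly many $j$ with $A_1\rho_j>r$ we used $\nu\le1$ instead. Minkowski's inequality now gives
\[
\int|u-u_B|^2d\nu\le CF(B)\,\Gamma(u)(5A_1B).
\]
Together with $(\mathrm{PI})$, this proves both inequalities for continuous $u$. By \eqref{tr1}, $\nu$ has finite energy integral, so it charges no set of zero capacity. The inequalities extend to $\F$ by approximation.
\end{proof}

It follows from $(\mathrm{Fr})$ that $\mu$ and $\kappa$ charge no set of zero capacity. If $u\in\F$ vanishes $\mu$-a.e., then \eqref{tr2} gives $\int_Bu^2dm\le CW_0(B)\Gamma(u)(5A_1B)$ whenever $4B\subset\Omega$. Summing over a cover of a compact set by small balls with bounded overlap, and letting their radius tend to zero, we get $u=0$ on $\Omega$. Thus $\mu$ has full quasi-support in $\Omega$.

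By the theory of killing and time change \cite[Sections 6.1 and 6.2]{FOT}, $\Q$ is closable and $(\Q,\D)$ is a regular Dirichlet form. Let $\mathsf A^\sigma$ denote the additive functional of the reference diffusion with Revuz measure $\sigma$. The process $X$ of $(\Q,\D)$ is the reference diffusion killed outside $\Omega$, killed at rate $d\mathsf A^\kappa$, and run with the clock $\mathsf A^\mu$. By \eqref{tr2} and $(\mathrm{CS})$, we have $\D\subset\F_{\rm loc}(\Omega)$.

Next, if $B(x,2r)\subset\Omega$, then
\begin{equation}\label{LS}
\Theta_s(x,\rho)\le C(\rho/r)^\theta\,\Theta_s(x,r)\qquad(0<\rho\le r).
\end{equation}
For $\rho\le r/2$ this follows by applying $(\mathrm{Fr})$ to $B(x,r/2)$, and for $\rho>r/2$ it follows from \eqref{mod}.

\begin{lemma}\label{scale}
For $x,y\in\Omega$ and $s>0$ we have $0<r_s(x)<\infty$, and:
\begin{enumerate}
\item[a)] $\Theta_s(x,r)\le C(r/r_s(x))^\theta$ for $r\le r_s(x)$;
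\item[b)] if $B(x,2r)\subset\Omega$, $K\ge1$ and $\Theta_s(x,r)\le K$, then $r\le CK^{1/\theta}r_s(x)$;
\item[c)] $r_s(y)\le C(r_s(x)+d(x,y))$;
\item[d)] for $s\le t$, $r_s\le r_t\le C(t/s)^{1/\theta}r_s$ and $c(s/t)^C\le F_s/F_t\le C(t/s)^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion and a) follow from \eqref{LS} and the full support of $\mu$. In b), \eqref{LS} shows that $\rho=cK^{-1/\theta}r$ is allowed in the definition of $r_s(x)$.

For c), we may assume $d(x,y)\le r:=r_s(y)/2$. Then $B(x,r)\subset B(y,r_s(y))$, so $\Theta_s(x,r)\le C$ by a), and b) applies. Finally, d) follows from $\Theta_t\le\Theta_s\le(t/s)\Theta_t$, a), b) and \eqref{mod}.
\end{proof}

By a), $r_s(x)\to0$ as $s\to0$, so all small times are admissible. By d), any time smaller than an admissible one is admissible.

\subsection{Proof of Proposition \ref{weights}}

\textbf{Step 1. The balls.} Put $h(x)=\inf_{y\in\Omega}(r_s(y)+d(x,y))$. This function is $1$-Lipschitz. It satisfies $cr_s\le h\le r_s$ by Lemma \ref{scale}\,c), and $h\le2\bar R$ by admissibility. Using Lemma \ref{scale}\,a), fix $\delta$ so small that
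\begin{equation}\label{delta}
A\delta\le\tfrac12,\qquad A_1^2\delta\le\tfrac12,\qquad\Theta_s(x,A\delta h(x))\le1\quad(x\in\Omega).
\end{equation}
Let $Z\subset\Omega$ be a maximal set with $d(z,z')\ge\delta(h(z)+h(z'))/8$ for $z\ne z'$. Maximality and the Lipschitz bound show that the balls $\frac12B_z$ cover $\Omega$. On $AB_z$ we have $h(z)/2\le h\le3h(z)/2$, so separation and the doubling of $m$ give bounded overlap. If $B_z$ meets $B_{z'}$, then $h(z)/h(z')\le(1+\delta)/(1-\delta)\le2$. This proves (1).

\textbf{Step 2. The weights.} Let $\chi_z=\chi_{\frac12B_z}$ and
\[
\phi=\frac{\sum_za_z\chi_z}{\sum_z\chi_z}\quad\text{on }\Omega.
\]
The sums are locally finite and the denominator is at least $1$. The derivative of this expression with respect to $\chi_z$ is $(a_z-\phi)/\sum_{z'}\chi_{z'}$, which is bounded by $1$ on $B_z$. The chain rule and bounded overlap give $\Gamma(\phi)\le C\sum_z\Gamma(\chi_z)$. Hence, by $(\mathrm{CS})$,
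\begin{equation}\label{wt0}
\int u^2d\Gamma(\phi)\le C\big(\E(u)+H(u)\big)\qquad(u\in\F\cap C_c(\Omega)).
\end{equation}

\textbf{Step 3. A local inequality.} For $v\in\F\cap C_c(\Omega)$, let $e_v$ be the measure $\Gamma(v)+v^2\sigma_s$. We claim that
\begin{equation}\label{loc}
\frac1{F(B_z)}\fint_{B_z}v^2dm\le C\,e_v\big(B(z,C_1h(z))\big).
\end{equation}
Let $r=r_s(z)$. If $20r\le d_\Omega(z)$, take $B=B(z,2r)$. Then $\Theta_s(B)>1$, so one of the measures $\mu/s$ and $\kappa$ gives $B$ mass at least $1/(2F(B))$. Part i) of $(\mathrm{Fr})$ provides a $B$-Frostman measure $\nu\le2F(B)\sigma_s$.

If $20r>d_\Omega(z)$, take a ball $B\supset B_z$ of radius $21r$ centered outside $\Omega$. Part ii) provides a $B$-Frostman measure $\nu$ with $v=0$ $\nu$-a.e. In both cases \eqref{tr2} gives \eqref{loc}.

\textbf{Step 4. Summation.} The enlarged balls in \eqref{loc} may have unbounded overlap, so we insert a weight. Let $0<\eps\le1$. If $w\in\Omega\cap B(z,C_1h(z))$, then $h(z)\ge h(w)/(1+C_1)$. For fixed $w$, only boundedly many such $z$ have $h(z)$ in a given dyadic interval. Therefore
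\[
\sum_z\frac{h(z)^{-2\eps}}{F(B_z)}\fint_{B_z}v^2dm\le\frac C\eps\int h^{-2\eps}de_v,
\]
with $C$ independent of $\eps$.

Let $\phi$ be the function of Step 2 for $a_z=\log h(z)$, so that $|\phi-\log h|\le2$. Take $v=e^{\eps\phi}u$ with $u\in\F\cap C_c(\Omega)$. The Leibniz rule and \eqref{wt0} give
\[
H(u)\le\frac C\eps\Big(\Q_s(u)+\eps^2\int u^2d\Gamma(\phi)\Big)\le\frac C\eps\Q_s(u)+C\eps H(u).
\]
Since $H(u)<\infty$, a small fixed $\eps$ gives \eqref{hardy}. Then \eqref{wt0} gives \eqref{wt}. Both extend to $\D$ by approximation and Fatou's lemma.\qed

\subsection{Length of chains}

A \emph{Whitney chain} is a finite sequence of Whitney balls in which consecutive balls meet. Given $x\in\Omega$, let $D_x(z)\in[1,\infty]$ be the least length of a Whitney chain that starts with a ball containing $x$ and ends with $B_z$. Let $\phi_{x,n}$ be the weight for $a_z=D_x(z)\wedge n$. Then $\phi_{x,n}(x)=1$.

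\begin{lemma}\label{chain}
Suppose $9A_1B\subset\Omega$, and put $K=1+\Theta_s(9A_1B)$. Any $x,y\in B$ are joined by a Whitney chain of length at most $C\sqrt K$.
\end{lemma}

\begin{proof}
Let $\phi=\phi_{x,n}$, let $r$ be the radius of $B$, and fix $w\in B$. Put $B^j=B(w,2^{1-j}r)$. By $(\mathrm{PI})$, by \eqref{wt} with $u=\chi_{A_1B^j}$, and by \eqref{LS},
\[
\fint_{B^j}|\phi-\phi_{B^j}|^2dm\le CF(B^j)\,\Q_s(\chi_{A_1B^j})\le C(1+2^{-j\theta}K).
\]
By Lemma \ref{scale}\,b), $r\le CK^{1/\theta}r_s(w)$. Hence $B^J$ lies in one Whitney ball for some $J\le C(1+\log K)$, and then $|\phi(w)-\phi_{B^J}|\le2$. Since $B\subset B^0$, telescoping gives
\[
|\phi(w)-\phi_B|\le2+C\sum_{j=0}^J(1+2^{-j\theta}K)^{1/2}\le C\sqrt K.
\]
Taking $w=x$ and $w=y$, we get $\min_{B_z\ni y}D_x(z)\wedge n\le\phi(y)\le C\sqrt K$. Let $n\to\infty$.
\end{proof}

\section{Heat Kernels on Inhomogeneous Fractals and Euclidean Domains}\label{s4}

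\subsection{All self-similar measures on rotated triangles}

The rotated triangle $K=K_\lambda$ is generated by the three maps $f_i(x)=(x+q_i)/2$ of the gasket and a fourth similitude $f_4$ of ratio less than $1/2$. The image of $f_4$ lies in the central hole, away from the outer boundary. Write $K_w=f_w(K)$.

Consider Cao's self-similar form \cite{Cao}, with resistance weights $(b,b,b,b')$. By \cite[Section 4]{CL}, it satisfies the hypotheses of Theorem \ref{res}. There $F(x,r)$ is comparable to the product of the resistance weights of a cell containing $x$ whose diameter is comparable to $r$. Take $\Omega=K$ and $\kappa=0$.

\begin{corollary}
Estimate \eqref{HKE} holds for the self-similar measure with any positive weights $\mu_1,\dots,\mu_4$, and the constants do not depend on the weights. If $\mu_1,\mu_2,\mu_3$ are not all equal, there are $a>0$, $x_n\in K$ and $t_n\to0$ such that
\[
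p_{t_n}(x_n,x_n)\le\frac{Ct_n^{\,a}}{V(x_n,r_{t_n}(x_n))}.
\]
\end{corollary}

Thus the waiting term cannot be omitted for any non-doubling self-similar measure on $K$.

\begin{proof}
The first assertion is Theorem \ref{res}. For the second, constants may depend on the weights. Suppose $\mu_1>\mu_2$; the other pairs are treated in the same way. The point $q=f_1(q_2)=f_2(q_1)$ satisfies $B(q,c2^{-k})\subset K_{12^k}\cup K_{21^k}$ and $F(q,2^{-k})\asymp b^k$. Put
\[
x_n=f_{12^n}(q_1),\qquad t=t_n=b^n(\mu_1\mu_2)^{n/2}.
\]
Since $W(x_n,c2^{-n})\le C(b\mu_2)^n$ and $W(x_n,C2^{-n})\ge c(b\mu_1)^n$, Lemma \ref{scale} gives $r_t(x_n)\asymp2^{-n}$ for large $n$.

By Lemma \ref{scale}\,b) and c), on each ball of a $t$-chain the function $r_t$ is at least $c$ times the radius and varies by a bounded factor. Consider a $t$-chain from $x_n$ of length at most $\eps n$. It stays within distance $2^{-n}e^{C\eps n}$ of $q$, and $r_t\ge2^{-n}e^{-C\eps n}$ on it.

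If the chain contained a point $w\in K_2$, then $B(w,r_t(w))$ would contain a subcell of $K_{21^k}$ of generation at most $n+C\eps n$, with $k\ge n-C\eps n$. This would give $W(w,r_t(w))\ge(b\mu_1)^ne^{-C\eps n}$, contrary to Lemma \ref{scale}\,a) for small $\eps$ and large $n$.

So the chain stays in $K_{12^k}$, and all its balls have $W\le(b\mu_2)^ne^{C\eps n}$. Its waiting term is then exponentially large in $n$. Hence $\Phi_t(x_n,x_n)\ge\eps n$. Since $F_t(x_n)/t\le C/V(x_n,r_t(x_n))$, the claim follows from \eqref{HKE}.
\end{proof}

\subsection{Sierpi\'nski carpets of any dimension}

Let $K\subset[0,1]^N$ be a generalized Sierpi\'nski carpet, or the cube itself, with cells of side $L^{-n}$. Let $\alpha$ be its Hausdorff dimension and $\beta$ its walk dimension. Brownian motion on $K$ satisfies $(\mathrm{HK})$ with $W_0=r^\beta$ \cite{BB,BBKT}, so $F(x,r)\asymp r^{\beta-\alpha}$ for $r\le1$. The following covers the self-similar time changes of these processes studied in \cite{BK,K3}.

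\begin{corollary}
Let $\mu$ be a self-similar measure on $K$ with positive weights and $\mu_{\max}:=\max_i\mu_i<L^{\beta-\alpha}$. Then \eqref{HKE} holds with $\Omega=K$ and $\kappa=0$. If $N=2$, the condition on the weights is automatic.
\end{corollary}

\begin{proof}
Let $B$ have radius $r\le2\sqrt N$, and let $n\ge0$ be minimal with $\sqrt NL^{-n}<r$. The union $E$ of the $n$-cells meeting $B$ satisfies $B\subset E\subset2B$. A ball of radius $\rho\asymp L^{-n-j}$ meets boundedly many $(n+j)$-cells. Each of those inside $E$ has measure at most $\mu_{\max}^j\mu(E)$, and cell boundaries are $\mu$-null. Hence
\[
\frac{F(y,\rho)}{F(B)}\cdot\frac{\mu(E\cap B(y,\rho))}{\mu(E)}\le C\big(\mu_{\max}L^{\alpha-\beta}\big)^j.
\]
For larger $r$, take $E=K$ and use the case just proved together with $F(B)=r^\beta$. This proves $(\mathrm{Fr})$. If $N=2$, then $\beta\ge2\ge\alpha$.
\end{proof}

\subsection{Schr\"odinger operators and Dirichlet conditions}

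Let $M=\R^N$ with $N\ge2$, and let $m$ and $\mu$ be Lebesgue measure. Let $\E(u)=\int a\nabla u\cdot\nabla u\,dx$ with $a$ symmetric, bounded, measurable and uniformly elliptic. Then $(\mathrm{HK})$ holds by Aronson's theorem \cite{Ar}, with $F(x,r)\asymp r^{2-N}$. Here are two examples of $(\mathrm{Fr})$.
\begin{itemize}
\item $\Omega=\R^N$ and $\kappa=U\,dx$, where $U\ge0$ satisfies $(\fint_BU^q)^{1/q}\le C\fint_BU$ on all balls for some $q>N/2$. H\"older's inequality gives i) with $E=B$ and $\theta=2-N/q$. All non-negative polynomials are of this kind.
\item $\Omega\subsetneq\R^2$ is simply connected and $\kappa=0$. For $x\notin\Omega$, every circle about $x$ meets $\R^2\setminus\Omega$. Choose such a point measurably on each circle, and take the image of the uniform law of the radius on $(0,r)$. This gives ii) with $\theta=1$.
\end{itemize}
Excluding the free case, define the critical radius
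\[
\ell(x)=\sup\{r\le d_\Omega(x)/10:\ F(x,r)\kappa(B(x,r))\le1\}.
\]
In the first example it is comparable to the radius used by Shen, who estimated the Green function by the distance $\int ds/\ell$ when $N\ge3$ \cite{Sh}. In the second, $\ell=d_\Omega/10$.

\begin{corollary}\label{euclid}
Under $(\mathrm{Fr})$, for all $t>0$ and $x,y\in\Omega$,
\begin{equation}\label{action}
p_t(x,y)\approx t^{-N/2}\exp\Big(-c\inf_\gamma\Big[\int_\gamma\frac{ds}\ell+\frac{|\gamma|^2}t+\frac t{\sup_\gamma\ell^2}\Big]\Big),
\end{equation}
where $\gamma$ runs over the rectifiable curves from $x$ to $y$ in $\Omega$ and $|\gamma|$ is the length.
\end{corollary}

For reverse H\"older potentials, upper bounds were given in \cite{Ku}. Matching bounds for confining potentials with a radial profile are in \cite{CW}. For Dirichlet kernels, see \cite{Da} for upper bounds and \cite{vdB} for lower bounds. In inner uniform domains, the bounds of \cite{GS} are more precise than \eqref{action}.

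\begin{proof}
Lemma \ref{scale}\,a)--c) hold for $s=\infty$ with the same proof, and $r_\infty=\ell$. In particular $r_t\asymp\ell\wedge\sqrt t$, and $\ell$ is comparable to a $1$-Lipschitz function $\tilde\ell\le\ell$. Let $S$ be the infimum in \eqref{action}.

\textbf{Step 1. $\Phi_t\asymp1+S$.} Take a $t$-chain with radii $r_i$. Then $\ell\ge cr_i$ on $B_i$. Let $\gamma$ be the polygon through the centers and through points of the consecutive intersections. It satisfies
\[
\int_\gamma\frac{ds}\ell\le Cn,\qquad|\gamma|^2\le4n\sum_ir_i^2\le Cnt,\qquad\sup_\gamma\ell\ge c\max_ir_i.
\]
Hence $S\le C\Phi_t$.

Conversely, let the bracket in \eqref{action} equal $k-1$ for a curve $\gamma$, and put $\rho=\sqrt{t/k}$. Then $|\gamma|\le k\rho$ and $\sup_\gamma\ell\ge\rho$. Place centers $x_i$ successively along $\gamma$, with radii $r_i=\eta(\tilde\ell(x_i)\wedge\rho)$ and spacing $r_i/2$ in arclength. This uses at most $Ck/\eta$ balls, so $\sum_iW(AB_i)\le C\eta t$. For a small fixed $\eta$ we obtain a $t$-chain. Its largest radius is at least $c\rho$, so its cost is at most $Ck$.

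\textbf{Step 2. The prefactor.} The prefactor in \eqref{HKE} is comparable to $t^{-N/2}Q^{1-N/2}$, where $Q=r_t(x)r_t(y)/t\le C$. This gives the lower bound. For the upper bound it suffices to prove, for some $\eps>0$, that
\begin{equation}\label{surv}
p_t(x,y)\le Ct^{-N/2}Q^\eps,
\end{equation}
and to take a suitable geometric mean with \eqref{HKE}.

Let $r>\ell(x)$. As in Step 3 of the proof of Proposition \ref{weights}, there is a Frostman measure $\nu$ at scale $r$ in $B(x,12r)$ that is either carried by $\R^N\setminus\Omega$ or bounded by $Cr^{2-N}\kappa$. Start the reference diffusion in $\overline{B(x,r)}$ and stop it when it leaves $B(x,24r)$. By the Green function bounds, $\mathsf A^\nu$ at that time has mean comparable to $r^{2-N}$. By Kac's moment formula, its second moment is at most $Cr^{2(2-N)}$. So it exceeds $cr^{2-N}$ with probability at least $c$.

In either case, $X$ is killed during this passage with probability at least $c$. Iterating, $X$ leaves $B(x,R)$ alive with probability at most $C(\ell(x)/R)^c$. The probability of staying in $B(x,R)$ until time $t$ is at most $CR^2/t$. Choosing $R^2=\ell(x)\sqrt t$ when $\ell(x)<\sqrt t$, we get
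\[
P_t1(x)\le C\big(r_t(x)/\sqrt t\big)^\eps.
\]
The semigroup property and the Gaussian bound give $p_t(x,y)\le Ct^{-N/2}P_{t/3}1(x)P_{t/3}1(y)$. This proves \eqref{surv}.
\end{proof}

\appendix
\section{Proof Details for Theorem \ref{main}}\label{app}

\subsection{Regularity and weighted bounds}

Fix an admissible $s$ and the corresponding Whitney balls.

\begin{lemma}\label{elliptic}
There are an integer $k_0$ and $\theta_2>0$ with the following property. Let $u$ belong to the domain of every power of $\mathcal L$, and put $u_k=(s\mathcal L)^ku$. Then $u$ is continuous. If $x\in\frac12B_z$ and
\[
S^2=\sum_{k=0}^{k_0+1}\Big(\fint_{B_z}u_k^2\,dm+F(B_z)\int_{B_z}u_k^2\,d\sigma_s\Big),
\]
then $|u(x)|\le CS$, and $\osc_{B(x,\rho)}u\le C(\rho/r_s(x))^{\theta_2}S$ for $\rho\le cr_s(x)$.
\end{lemma}

\begin{proof}
Let $r=\delta h(z)/2$ and $B=B(x,r)\subset B_z$. Put
\[
\nu=F(B)\,\sigma_s|_B+\frac{m|_B}{m(B)}.
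\]
By Lemma \ref{scale}\,a) and the scaling of $W_0$, we have $\nu(B)\le C$ and
\[
F(y,\rho)\,\nu(B(y,\rho))\le C(\rho/r)^\theta F(B)\qquad(y\in B,\ \rho\le2r).
\]
Let $B'=B(x,r')$ with $r'\le r$, and let $G'$ be the integral operator with kernel $g_{B'}/F(B)$ with respect to $\nu$. For $q>1$, $(\mathrm G)$ and \eqref{mod} give
\begin{equation}\label{Lq}
\sup_{y\in B'}\Big\|\frac{g_{B'}(y,\cdot)}{F(B)}\Big\|_{L^q(\nu)}\le C\sum_{j\ge0}\Big(\frac{2^{-j}r'}r\Big)^{\theta/q-\xi(1-1/q)}\le C\Big(\frac{r'}r\Big)^{\theta/2}.
\end{equation}
For the last inequality, take $1-1/q=1/(2k_0)$ with $k_0$ large and fixed. Put $1/q_j=1/2-j/(2k_0)$ for $0\le j\le k_0$, so that $q_0=2$ and $q_{k_0}=\infty$. The kernel is symmetric. By Young's inequality, $G'$ is therefore bounded from $L^{q_j}(\nu)$ to $L^{q_{j+1}}(\nu)$.

For $\psi\in\F\cap C_c(B)$ we have
\[
\E(u_k,\psi)=\frac1s\int u_{k+1}\psi\,d\mu-\int u_k\psi\,d\kappa=\frac1{F(B)}\int f_k\psi\,d\nu,
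\]
where $|f_k|\le|u_k|+|u_{k+1}|$. Since $f_k\in L^2(\nu)$, the measure $|f_k|\nu$ has finite Green energy in $B'$. Hence $v=u_k-G'f_k$ is harmonic in $B'$.

Take $B'=2^{-j}B$ with $j<k_0$. Applying $(\mathrm{MV})$ to $v$, and using $m|_{B'}/m(B')\le C\nu$, we obtain
\[
\|u_k\|_{L^{q_{j+1}}(2^{-j-1}B,\nu)}\le C\|u_k\|_{L^{q_j}(2^{-j}B,\nu)}+C\|u_{k+1}\|_{L^{q_j}(2^{-j}B,\nu)}.
\]
After $k_0$ steps, $|u_0|+|u_1|\le CS$ holds $\nu$-a.e.\ on $2^{-k_0}B$.

Now let $\rho\le4^{-k_0}r$ and take $r'=\sqrt{\rho r}$. On $B'$ we have $|G'f_0|\le C(r'/r)^{\theta/2}S$ by \eqref{Lq}. By $(\mathrm{MV})$, the harmonic function $u-G'f_0$ has oscillation at most $C(\rho/r')^{\theta_1}S$ on $B(x,\rho)$. This bounds the essential oscillation of $u$ as claimed. As $x$ is arbitrary, $u$ has a continuous version, which agrees q.e.\ with the quasi-continuous one.
\end{proof}

\begin{lemma}\label{kernel}
The semigroup has a jointly continuous kernel. There is $\alpha_0>0$ such that for each bounded weight $\phi$, each $|\alpha|\le\alpha_0$ and each $\tau\ge s/2$,
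\begin{equation}\label{K}
\int p_\tau(x,w)^2e^{2\alpha(\phi(w)-\phi(x))}d\mu(w)\le C\,\frac{F_s(x)}s\,e^{C\alpha^2\tau/s}.
\end{equation}
Moreover, for $\tau\ge s$, $\rho\le cr_s(x)$ and $x',y'\in B(x,\rho)$,
\begin{equation}\label{hol}
|p_\tau(x',y')-p_\tau(x,x)|\le C\Big(\frac\rho{r_s(x)}\Big)^{\theta_2}\frac{F_s(x)}s.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_0=(16C_0)^{-1/2}$, $\psi=\alpha\phi$ and $\omega=16C_0\alpha^2/s\le1/s$. Put $\mathfrak b(u,v)=\Q(u,v)+\omega(u,v)$. By \eqref{wt}, multiplication by $e^{\pm\psi}$ preserves $\D$, and
\[
\int u^2d\Gamma(\psi)\le\tfrac1{16}\mathfrak b(u,u).
\]
The form $\mathfrak a(u,v)=\mathfrak b(e^{-\psi}u,e^\psi v)$ satisfies
\[
\mathfrak a(u,v)-\mathfrak b(u,v)=\int v\,d\Gamma(u,\psi)-\int u\,d\Gamma(v,\psi)-\int uv\,d\Gamma(\psi).
\]
The right side is at most $\frac9{16}\mathfrak b(u,u)^{1/2}\mathfrak b(v,v)^{1/2}$ in absolute value. Thus $\mathfrak a$ is closed and sectorial, with vertex $0$ and an absolute angle. Its operator $T=e^\psi(\mathcal L+\omega)e^{-\psi}$ therefore satisfies $\|T^ke^{-\tau T}\|\le C_k\tau^{-k}$ \cite[Chapter 1]{Ou}.

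Let $f\in L^2(\mu)$ and $v_k=e^\psi(s\mathcal L)^kP_\tau f$. Since $s\omega\le1$ and $s\le2\tau$, we get
\[
\|v_k\|+s\|Tv_k\|\le C_ke^{\omega\tau}\|e^\psi f\|.
\]
Consequently
\[
\Q_s(v_k)\le C(Tv_k,v_k)+s^{-1}\|v_k\|^2\le C_ks^{-1}e^{2\omega\tau}\|e^\psi f\|^2.
\]
Apply Lemma \ref{elliptic} to $u=P_\tau f$. As $\psi$ has bounded oscillation on $B_z$, \eqref{hardy} gives
\begin{equation}\label{point}
|P_\tau f(x)|^2\le CS^2\le C\,\frac{F_s(x)}s\,e^{2\omega\tau}\big\|e^{\psi-\psi(x)}f\big\|^2.
\end{equation}

Taking $\alpha=0$, we find $k_{\tau,x}\in L^2(\mu)$ with $P_\tau f(x)=(k_{\tau,x},f)$. The oscillation bound gives, for $d(x,x')\le cr_s(x)$,
\[
\|k_{\tau,x}-k_{\tau,x'}\|\le C\Big(\frac{d(x,x')}{r_s(x)}\Big)^{\theta_2}\Big(\frac{F_s(x)}s\Big)^{1/2}.
\]
Since $s$ can be arbitrarily small, $p_\tau(x,y)=(k_{\tau/2,x},k_{\tau/2,y})$ is a jointly continuous kernel for all $\tau>0$, and $p_\tau(x,\cdot)=k_{\tau,x}$. This also proves \eqref{hol}. Finally, \eqref{K} is the dual form of \eqref{point}, with $\alpha$ replaced by $-\alpha$.
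\end{proof}

In particular, $p_\tau(x,x)$ is non-increasing in $\tau$, and
\begin{equation}\label{diag}
p_\tau(x,y)^2\le p_\tau(x,x)p_\tau(y,y),\qquad p_\tau(x,x)\le CF_s(x)/s\quad(\tau\ge s).
\end{equation}

\subsection{The upper bound}\label{upper}

Fix an admissible $t$, points $x,y\in\Omega$ and an integer $n\ge1$. Use the Whitney balls for $s=t/(3n)$, and let $\phi=\phi_{x,n+1}$. With a constant $\eps>0$ chosen below, we show that in each of two cases
\begin{equation}\label{goal}
p_t(x,y)\le C\,\frac{\sqrt{F_s(x)F_s(y)}}s\,e^{-cn}.
\end{equation}

\emph{Case (1): $D_x(z)>n$ for every $B_z\ni y$.} Then $\phi(y)-\phi(x)=n$. Apply the Cauchy--Schwarz inequality to $p_t(x,y)=\int p_{t/2}(x,\cdot)p_{t/2}(y,\cdot)\,d\mu$, using \eqref{K} at $x$ with $\alpha$ and at $y$ with $-\alpha$. This gives
\[
p_t(x,y)\le C\,\frac{\sqrt{F_s(x)F_s(y)}}s\,e^{C\alpha^2n-\alpha n}.
\]
A small fixed $\alpha>0$ yields \eqref{goal}.

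\emph{Case (2): $W(B_z)\le\eps s$ whenever $D_x(z)\le n$.} Let $U$ be the union of the balls $\frac12B_z$ with $D_x(z)\le n$. For $u\in\D$, condition $(\mathrm{Fr})$ for $\frac12B_z$ and \eqref{tr1} give
\[
\int_{\frac12B_z}u^2d\mu\le CW(B_z)\Big(\Gamma(u)(AB_z)+\frac1{F(B_z)}\fint_{B_z}u^2dm\Big).
\]
Summing and using \eqref{hardy}, we get $\int_Uu^2d\mu\le C_2\eps(s\Q(u)+\|u\|^2)$. Fix $\eps=1/(2C_2)$. Then
\begin{equation}\label{gap}
\|u\|^2\le s\Q(u)+2\int_{\Omega\setminus U}u^2d\mu.
\end{equation}
Each point outside $U$ lies in some $B_z$ with $D_x(z)>n$, so $\phi\ge n$ there. By \eqref{K} with a small fixed $\alpha$,
\[
\int_{\Omega\setminus U}p_\tau(x,\cdot)^2d\mu\le J:=C\,\frac{F_s(x)}s\,e^{-cn}\qquad(s/2\le\tau\le t/2).
\]
The function $Y(\tau)=\|p_\tau(x,\cdot)\|^2$ satisfies $Y'=-2\Q(p_\tau(x,\cdot))$. By \eqref{gap}, $Y'\le-2(Y-2J)/s$ on this interval. Hence
\[
p_t(x,x)=Y(t/2)\le e^{-(3n-1)}Y(s/2)+2J\le C\,\frac{F_s(x)}s\,e^{-cn}.
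\]
Together with \eqref{diag}, this gives \eqref{goal}.

Suppose that neither case occurs. Then there is a Whitney chain of length at most $3n$ that goes from $x$ to a ball with $W(B_z)>\eps s$, returns to $x$, and goes on to $y$. Since $\Theta_s(AB_z)\le1$ for all Whitney balls and $3ns=t$, it is a $t$-chain. Its cost is at most $3n(1+1/\eps)$.

Therefore \eqref{goal} holds for every $n$ with $3n(1+1/\eps)<\Phi_t(x,y)$. By Lemma \ref{scale}\,d), replacing $s$ by $t$ in its prefactor costs a factor $Cn^C$, which the exponential absorbs. Take the largest such $n$, or let $n\to\infty$ if $\Phi_t(x,y)=\infty$. If there is no such $n$, then $\Phi_t(x,y)\le C$, and \eqref{diag} with $s=t$ suffices. This proves the upper bound.

\subsection{The lower bound}\label{lower}

\begin{lemma}\label{step}
Let $s$ be admissible, $w\in\Omega$ and $B=B(w,r)$ with $r\le\delta h(w)$. From q.e.\ point of $6B$, the process $X$ enters $\overline B$ by time $C_3s$ with probability at least $c$.
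\end{lemma}

\begin{proof}
By \eqref{delta}, the ball $A_1B$ is relatively compact in $\Omega$ and has radius at most $\bar R/A_1$. Also $r_s\ge2A_1r$ on it. Start the reference diffusion at $y\in6B$. By $(\mathrm G)$ and Lemma \ref{scale}\,a), the mean of $\mathsf A^\mu/s+\mathsf A^\kappa$ at the exit time of $A_1B$ is
\[
\int g_{A_1B}(y,\cdot)\,d\sigma_s\le C\sum_{j\ge0}\Theta_s(y,2^{1-j}A_1r)\le C.
\]
Choose $C_3$ large. By $(\mathrm{Hit})$ and Markov's inequality, with probability at least $c$ the diffusion hits $B$ before that exit time, with $\mathsf A^\mu\le C_3s$ and $\mathsf A^\kappa\le C_3$. Such a path survives the killing with probability at least $e^{-C_3}$.
\end{proof}

We may assume $\Phi_t(x,y)<\infty$. Put $k=2\Phi_t(x,y)\ge2$, and take a $t$-chain $B_1,\dots,B_n$ from $x$ to $y$ of cost at most $k$. Then $n\le k$, and one of its balls $B_*$, of radius $r_*$, satisfies $W(B_*)\ge t/k$. Constants and powers of $k$ will be absorbed into $e^{-Ck}$.

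\textbf{Step 1. Waiting.} Let $\chi=\chi_{B_*}$. Since $F(AB_*)\kappa(AB_*)\le1$, we have $\Q(\chi)\le C/F(B_*)$. Also $\|\chi\|^2\ge\mu(B_*)$. Jensen's inequality for the spectral measure of $\chi$ gives
\[
(P_t\chi,\chi)\ge\|\chi\|^2\exp\big(-t\Q(\chi)/\|\chi\|^2\big)\ge\mu(B_*)e^{-Ck}.
\]
By \eqref{diag}, the left side is at most $\mu(2B_*)^2\sup_{w\in2B_*}p_t(w,w)$. Moreover,
\[
\frac t{kF(B_*)}\le\mu(B_*)\le\mu(2B_*)\le\frac{Ct}{F(B_*)}.
\]
Hence some $w\in2B_*$ satisfies $p_t(w,w)\ge e^{-Ck}F(B_*)/t$.

Since $B_*\subset B(w,3r_*)\subset5B_*$, we have $c/k\le\Theta_t(w,3r_*)\le C$. Lemma \ref{scale}\,a) and b) give $cr_*\le r_t(w)\le Ck^{1/\theta}r_*$. By \eqref{mod},
\[
p_t(w,w)\ge e^{-Ck}F_t(w)/t.
\]
Now use \eqref{hol} with $s=t/2$, and the monotonicity of $p_\tau(w,w)$. For a large fixed $C_4$, the closure $S$ of $B(w,e^{-C_4k}r_t(w))$ satisfies
\begin{equation}\label{wait}
p_\tau(x',y')\ge e^{-Ck}F_t(w)/t\qquad(x',y'\in S,\ t/2\le\tau\le t).
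\end{equation}

\textbf{Step 2. Travelling.} Use the Whitney balls for $s=\eta t/k$, with $\eta\in(0,1)$ to be fixed. Since $A\ge18A_1$, Lemma \ref{chain} applies to each $2B_i$. So $x$ is joined to $w$ by a Whitney chain of length at most
\begin{equation}\label{len}
C\sum_{i=1}^n\Big(1+\sqrt{W(AB_i)/s}\Big)\le C\big(n+\sqrt{nt/s}\big)\le C\eta^{-1/2}k.
\end{equation}
Consecutive balls satisfy $\overline{B_z}\subset6B_{z'}$. After the last one, append balls centered at $w$, halving the radius each time, until a ball lies in $S$. Since $h(w)\le r_t(w)$, this adds at most $Ck$ balls.

Lemma \ref{step} applies to each of these at most $C\eta^{-1/2}k$ steps. The total time is at most $C\eta^{-1/2}ks=C\sqrt\eta\,t$, with $C$ independent of $\eta$. Fix $\eta$ so that this is at most $t/4$. By the strong Markov property, from q.e.\ point near $x$ the process enters $S$ by time $t/4$ with probability at least $e^{-Ck}$. The same holds near $y$.

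\textbf{Step 3. Conclusion.} Outside a properly exceptional set, $p_\tau$ is the transition density of $X$. Apply the strong Markov property at the entrance time of $S$. By continuity of the kernel, for $v\in\{x,y\}$, $v'\in\Omega$ and $\tau\ge t/2$,
\[
p_\tau(v,v')\ge e^{-Ck}\inf\{p_{\tau'}(w',v'):\ w'\in S,\ \tau-t/4\le\tau'\le\tau\}.
\]
Use this first at $x$ and then, by symmetry, at $y$. With \eqref{wait} we obtain
\[
p_t(x,y)\ge e^{-Ck}F_t(w)/t.
\]
Along a Whitney chain, $F_s$ changes by a bounded factor at each step. By \eqref{len} and Lemma \ref{scale}\,d), we have $F_t(w)\ge e^{-Ck}F_t(x)$, and likewise $F_t(w)\ge e^{-Ck}F_t(y)$. This proves the lower bound and completes the proof of Theorem \ref{main}.\qed

\end{document}
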